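\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\wC}{\widehat{\mathbb{C}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{No wandering domains for random rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sullivan's theorem states that a rational map has no wandering Fatou components. Its analogue for arbitrary bounded sequences of rational maps is false.

We prove that it holds almost surely for every stationary random sequence in a compact set of rational maps of degree at least two. There is no assumption on hyperbolicity, on critical orbits or on the regularity of the noise. Each Fatou component is either attracted to a critical orbit, or is asymptotically isometric and recurrent. For independent maps with different Julia sets, every stable orbit synchronizes with infinitely many restarted copies of itself. Examples based on critical intermittency show that two natural stronger statements fail.
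\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Fatou set of a random composition of rational maps. The main result is a no wandering domains theorem that is valid for all stationary noise on a compact set of maps of degree at least two. It covers iterated function systems with independent or Markovian choices, quasi-periodically forced maps, and almost all fibers of holomorphic skew products. We also describe the dynamics inside the Fatou components, and we use critical intermittency to show where the analogy with a single map ends.

Random iteration of rational maps goes back to Forn{\ae}ss and Sibony \cite{fs91}. The Fatou set is well understood under additional hypotheses. Examples are small generic absolutely continuous noise near a map with attracting cycles \cite{fs91}, hyperbolicity or semi-hyperbolicity \cite{se99,su01,su06}, and the condition that every point can be mapped into the Fatou set of the whole semigroup \cite{su11}. Simple systems violate all of these. Homburg, Peters and Rabodonandrianandraina \cite{hpr} studied pairs of maps for which a superattracting fixed point of one map is sent by the other to a common fixed point that repels on average. Their orbits display critical intermittency, known for interval maps from \cite{agh18,hkrvz}, and in their quadratic example the semigroup has empty Fatou set.

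\subsection{Wandering domains for one map and for sequences of maps}

The model for our results is the following classical statement.

\begin{theorem}[Fatou, Sullivan, see \cite{s85,m06}]\label{t:classical}
Let $f$ be a rational map of degree at least two and let $V$ be a Fatou component. Then $f^{n+m}(V)=f^m(V)$ for some $n\ge1$ and $m\ge0$. Either the orbits in $V$ are asymptotic to a critical orbit, suitably shifted in time, or $f^m(V)$ is a rotation domain.
\end{theorem}

Comerford \cite{c03} showed that both parts break down for bounded sequences of polynomials. One may still hope that such sequences are invisible to every stationary process. Sullivan's proof does not decide this, since it depends on a finite dimensional space of deformations.

Write $f^n_\omega$ for the composition of the first $n$ maps in a realization $\omega$ of the noise, and $\sigma$ for the time shift. We will prove that any measurable choice of Fatou components $V_\omega$ satisfies, almost surely,
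\[
f^{n+m}_\omega(V_\omega)=f^m_{\sigma^n\omega}(V_{\sigma^n\omega})
\]
for some $n\ge1$ and $m\ge 0$. In terms of orbits: if a point $z$ is stable, then its orbit ends up in the same Fatou component as the orbit that starts from $z$ at a suitable later time. The two orbits can moreover be made asymptotically as close as we like in the hyperbolic metric.

The closest earlier work is that of Ye \cite{y1,y2}, who recently proved Sullivan's theorem by means of hyperbolic area and applied the method to elliptic polynomial skew products. See \cite{prw,dpu} for subsequent work on entire functions. The use of hyperbolic area in Lemma~\ref{l:area} is Ye's idea. We give it a form that needs no periodic points, no injectivity and no simple connectivity. Combined with an isoperimetric inequality it then yields recurrence of points, and not only of components.

\medskip

Section~\ref{s:general} proves the no wandering domains theorem and the dichotomy for Fatou components (Theorems~\ref{t:nowandering} and~\ref{t:classification}). Section~\ref{s:iid} treats independent maps, for which nonconstant limit functions occur only if all maps have the same measure of maximal entropy (Theorem~\ref{t:iid}). Section~\ref{s:examples} contains two examples in degree $2$. In the first, with independent maps, there are infinitely many Fatou components that never merge. In the second, with stationary noise, the images of a Fatou component shrink to points. Neither can happen for a single map.

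\section{Random iteration on the Riemann sphere}\label{s:general}

\noindent{\bf Key assumptions.} Let $\cK$ be a compact set of rational maps with degrees between $2$ and $D$. Let $\sigma$ be a measure preserving map of a standard Borel probability space $(\Sigma,\nu)$, and let $\omega\mapsto f_\omega\in\cK$ be measurable. We do not require $\sigma$ to be invertible or ergodic.

\medskip

These data define the skew product $F(\omega,z)=(\sigma\omega,f_\omega(z))$, with iterates $F^n(\omega,z)=(\sigma^n\omega,f^n_\omega(z))$. The Fatou set $\cF_\omega$ is the largest open set on which $(f^n_\omega)_{n\ge0}$ is normal, and the Julia set $J_\omega$ is its complement. We have $f_\omega^{-1}(J_{\sigma\omega})=J_\omega$, so $f_\omega$ maps each component of $\cF_\omega$ properly onto a component of $\cF_{\sigma\omega}$. We need two known facts.

\begin{theorem}[Jonsson \cite{j00}, Sumi \cite{su06}]\label{t:known}
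The following hold for all $\omega$.
\begin{enumerate}
\item The normalized pullbacks of spherical area by $f^n_\omega$ converge to a probability measure $\mu_\omega$ with continuous potentials and with support $J_\omega$. It depends continuously on the sequence $(f_{\sigma^n\omega})\in\cK^{\mathbb N}$.
\item The set $J_\omega$ is uniformly perfect and its diameter is bounded below, with constants that depend only on $\cK$.
\end{enumerate}
\end{theorem}

Give each component of $\cF_\omega$ its hyperbolic metric of curvature $-1$. Write $\alpha_\omega$ for the area form and $d_\omega$ for the distance, with $d_\omega=\infty$ between different components. Write $B_\omega(X,R)$ for the $R$-neighborhood of a point or set $X$.

Item (2) has two standard consequences, see \cite{sug98}. There is $\ell>0$ such that every noncontractible closed curve in any $\cF_\omega$ has length at least $\ell$. And there are sets $Z_\omega\subset J_\omega$ of three points whose mutual spherical distances are bounded below, uniformly in $\omega$. In particular spherical distance is at most a constant times $d_\omega$.

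By item (1) the map $\omega\mapsto J_\omega$ is measurable, and we choose $Z_\omega$ measurably. Since the hyperbolic density depends continuously on the omitted set, the sets and functions of $\omega$ used below are measurable.

\subsection{Hyperbolic geometry of the Fatou set}

The maps $f_\omega$ do not increase hyperbolic distance. Hence for $z,w\in\cF_\omega$ there is a monotone limit
\[
\delta_\omega(z,w)=\lim_{n\to\infty}d_{\sigma^n\omega}\big(f^n_\omega(z),f^n_\omega(w)\big)\in[0,\infty].
\]
It is finite precisely if the two orbits eventually lie in the same component. We then say that $z$ and $w$, or their components, \emph{merge}. A component $V$ is \emph{contracting} if $\delta_\omega$ vanishes on $V\times V$, and \emph{neutral} otherwise.

The first lemma follows the treatment of simply connected wandering domains of entire functions in \cite{befrs}.

\begin{lemma}\label{l:types}
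Let $V$ be a component of $\cF_\omega$ and $z\in V$. Put $V_n=f^n_\omega(V)$ and $z_n=f^n_\omega(z)$, and let $a_n\in[0,1]$ be the hyperbolic norm of the derivative of $f_{\sigma^n\omega}$ at $z_n$.
\begin{enumerate}
\item If $V$ is contracting, then $V_n$ contains a critical point of $f_{\sigma^n\omega}$ for infinitely many $n$.
\item If $V$ is neutral, then $\prod_{n\ge k}a_n\to1$ as $k\to\infty$.
\item For each $R>0$ there is $\eta(R)>0$ such that $\prod_{n\ge k}a_n>1-\eta(R)$ implies
\[
f^{m-k}_{\sigma^k\omega}\big(B_{\sigma^k\omega}(z_k,R+1)\big)\supset B_{\sigma^m\omega}(z_m,R)\quad\text{for all }m\ge k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Lift the maps to the universal covers $(\mathbb D,0)\to(V_n,z_n)$. This gives self-maps $g_n$ of $\mathbb D$ with $g_n(0)=0$ and $|g_n'(0)|=a_n$. A self-map of $\mathbb D$ that fixes $0$, with derivative of modulus close to $1$ there, is close to a rotation on any given compact set. Item (3) follows from this and Rouch\'e's theorem.

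Suppose $\sum(1-a_n)<\infty$. Then $\prod_{n\ge k}a_n\to1$. For large $k$, a point at hyperbolic distance $\ell/4$ from $0$ therefore stays at distance between $\ell/8$ and $\ell/4$ under all $g_{m-1}\circ\dots\circ g_k$. The covering maps preserve such distances from $0$, and $V$ maps onto $V_k$. So $V$ is neutral.

Suppose $\sum(1-a_n)=\infty$. The Schwarz--Pick lemma for $g_n(w)/w$ gives
\[
|g_n(w)|\le|w|\,\frac{a_n+|w|}{1+a_n|w|}\le|w|\Big(1-\tfrac12(1-a_n)(1-|w|)\Big).
\]
Hence $g_n\circ\dots\circ g_0\to0$, and $V$ is contracting. If $V_n$ contains no critical point, then $V_n\to V_{n+1}$ is a covering and $a_n=1$. This cannot hold for all large $n$. The two cases together prove (1) and (2).
\end{proof}

The next lemma rests on the linear isoperimetric inequality for complements of uniformly perfect sets, due to Fern\'andez and Rodr\'{\i}guez \cite{fr90}. We include a proof to exhibit the uniform constant.

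\begin{lemma}\label{l:growth}
Let $h=(1+2\pi/\ell)^{-1}$. For every finite $X\subset\cF_\omega$ and $0<r<R$,
\[
\alpha_\omega\big(B_\omega(X,R)\big)\ge e^{h(R-r)}\,\alpha_\omega\big(B_\omega(X,r)\big).
\]
\end{lemma}

\begin{proof}
Let $E\Subset\cF_\omega$ be a domain bounded by finitely many disjoint piecewise smooth Jordan curves, of total length $L$. We claim $h\,\alpha_\omega(E)\le L$. Filling in holes, we may assume that each of the $k$ complementary components of $E$ meets $J_\omega$. If $k=1$, then $E$ lifts to the hyperbolic plane, where area is at most perimeter.

If $k\ge2$, then no boundary curve is contractible, so $k\le L/\ell$. Lift $E$ to the covering surface defined by the image of $\pi_1(E)$. This surface has no cusps. It consists of a convex core of area at most $2\pi(k-2)$ and finitely many funnels. Let $t$ be the distance to the core. The vector field $\tanh(t)\nabla t$ vanishes on the core, has norm less than $1$, and has divergence $1$ on the funnels. The divergence theorem gives $\alpha_\omega(E)\le2\pi(k-2)+L$, which proves the claim.

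For almost every $t$ the claim applies to each component of $B_\omega(X,t)$. By the coarea formula, the derivative of the increasing function $\log\alpha_\omega(B_\omega(X,t))$ is thus at least $h$ almost everywhere.
\end{proof}

We now bound the area that can be filled by forward images. The point of the following lemma is that the coefficient of $N$ does not depend on $M$.

\begin{lemma}\label{l:area}
There are open sets $E^1_\omega\subset E^2_\omega\subset\cdots$ with union $\cF_\omega$, and constants $C_M$, such that for all $\omega$, $M$ and $N$,
\[
\alpha_{\sigma^N\omega}\Big(\bigcup_{n=0}^Nf^{N-n}_{\sigma^n\omega}\big(E^M_{\sigma^n\omega}\big)\Big)\le C_M+4\pi(2D+1)N.
\]
\end{lemma}

\begin{proof}
For a finite set $P$ of at least three points, let $\beta_P$ be the hyperbolic area form of $\wC\setminus P$. It increases with $P$, and has total mass $2\pi(|P|-2)$ by Gauss--Bonnet. Define
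\[
P^M_\omega=\bigcup_{j=0}^M(f^j_\omega)^{-1}(Z_{\sigma^j\omega})\subset J_\omega,\qquad
E^M_\omega=\{z\in\cF_\omega\;:\;\alpha_\omega(z)<2\beta_{P^M_\omega}(z)\}.
\]

We first check that these sets exhaust $\cF_\omega$. On an open set that misses $\bigcup_MP^M_\omega$, each $f^j_\omega$ omits the uniformly separated triple $Z_{\sigma^j\omega}$. By Montel's theorem $\bigcup_MP^M_\omega$ is therefore dense in $J_\omega$. Given $z\in\cF_\omega$, take universal coverings $\mathbb D\to\wC\setminus P^M_\omega$ that send $0$ to $z$. They form a normal family, with derivatives at $0$ bounded below. A limit map omits every $P^M_\omega$ by Hurwitz's theorem. Being open, it omits $J_\omega$. The Schwarz--Pick lemma now gives $\lim_M\beta_{P^M_\omega}(z)\ge\alpha_\omega(z)$, so $z\in E^M_\omega$ for large $M$.

Fix $\omega$ and $M$, drop $M$ from the notation, and write an index $n$ for $\sigma^n\omega$. Let $Q$ be the union of $P_{n+1}$, the set $f_n(Z_n)$ and the critical values of $f_n$. Then $|Q|\le|P_{n+1}|+2D+1$. So $\beta_Q-\beta_{P_{n+1}}$ is nonnegative, with mass at most $2\pi(2D+1)$. The map $f_n$ is a covering over $\wC\setminus Q$, and $P_n\subset f_n^{-1}(Q)$. Hence $f_n^*\beta_Q=\beta_{f_n^{-1}(Q)}\ge\beta_{P_n}$. As $f_n^*\alpha_{n+1}\le\alpha_n$, we obtain
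\begin{equation}\label{e:excess}
f_n^*(\alpha_{n+1}-2\beta_Q)\le\alpha_n-2\beta_{P_n}\quad\text{almost everywhere on }\cF_n.
\end{equation}

Put $Y_0=E_0$ and $Y_{n+1}=f_n(Y_n)\cup E_{n+1}$, and consider the excess area
\[
e_n=\int_{Y_n}(\alpha_n-2\beta_{P_n})^+.
\]
The integrand vanishes on $E_n$. So $e_0=0$, and
\begin{align*}
e_{n+1}&\le\int_{f_n(Y_n)}(\alpha_{n+1}-2\beta_Q)^++4\pi(2D+1)\\
&\le\int_{Y_n}f_n^*(\alpha_{n+1}-2\beta_Q)^++4\pi(2D+1)\le e_n+4\pi(2D+1).
\end{align*}
The second inequality holds because the change of variables counts each point of $f_n(Y_n)$ at least once. The third is \eqref{e:excess}. Finally $\alpha_N(Y_N)\le e_N+4\pi|P_N|$, and $|P_N|\le3(M+1)D^M$.
\end{proof}

\subsection{No wandering domains}

A \emph{random Fatou component} is a measurable set $\mathcal V\subset\Sigma\times\wC$ whose fiber $V_\omega$ is a component of $\cF_\omega$ for $\omega$ in a set $A$ of positive measure, and is empty for other $\omega$. It is \emph{wandering} if the sets $F^n(\mathcal V)$, $n\ge0$, are pairwise disjoint. When $\Sigma$ is a point this is the usual notion.

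\begin{theorem}\label{t:nowandering}
Under the key assumptions there are no wandering random Fatou components. In fact, for almost every $\omega\in A$ there are infinitely many $n$ such that $\sigma^n\omega\in A$ and
\[
f^{n+m}_\omega(V_\omega)=f^m_{\sigma^n\omega}(V_{\sigma^n\omega})\quad\text{for all large }m.
\]
\end{theorem}

The counterpart of the rest of Theorem~\ref{t:classical} concerns individual orbits and involves no measurable choices.

\begin{theorem}\label{t:classification}
For almost every $\omega$, every component $V$ of $\cF_\omega$ and every $z\in V$, one of the following holds.
\begin{enumerate}
\item $V$ is contracting. There are infinitely many $n$ with $z\in\cF_{\sigma^n\omega}$ and $\delta_{\sigma^n\omega}(f^n_\omega(z),z)=0$. There are also infinitely many $k$ for which $f_{\sigma^k\omega}$ has a critical point $c\in f^k_\omega(V)$, and then $\delta_{\sigma^k\omega}(f^k_\omega(z),c)=0$.
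\item $V$ is neutral, so the maps along the orbit are asymptotically isometric in the sense of Lemma~\ref{l:types}(2). For every $\varepsilon>0$ there are infinitely many $n$ with $z\in\cF_{\sigma^n\omega}$ and $\delta_{\sigma^n\omega}(f^n_\omega(z),z)<\varepsilon$.
\end{enumerate}
\end{theorem}

For a single map, case (1) consists of the attracting and parabolic basins, and case (2) of the rotation domains and their preimages. Both theorems follow from one recurrence statement.

\begin{proposition}\label{p:recurrence}
Let $A\subset\Sigma$ and $\zeta:A\to\wC$ be measurable, with $\zeta(\omega)\in\cF_\omega$. For almost every $\omega\in A$ and every $\varepsilon>0$ there are infinitely many $n$ with $\sigma^n\omega\in A$ and
\[
\delta_{\sigma^n\omega}\big(f^n_\omega(\zeta(\omega)),\zeta(\sigma^n\omega)\big)<\varepsilon.
\]
\end{proposition}

\begin{proof}
Suppose not. Then there are $\varepsilon\in(0,\ell)$, an integer $q\ge1$ and a set $A_1\subset A$ of positive measure such that the inequality fails whenever $n\ge q$ and $\omega,\sigma^n\omega\in A_1$. We may assume that the component of $\zeta(\omega)$ is contracting for all $\omega\in A_1$, or neutral for all $\omega\in A_1$. Put $\kappa=\nu(A_1)/(2q)$.

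Let $A_2\subset A_1$ be any set with $\nu(A_2)\ge\nu(A_1)/2$, and let $N\ge1$. By invariance of $\nu$, some $\omega$ visits $A_2$ at least $q\kappa N$ times before time $N$. Keeping one residue class modulo $q$, we obtain a set $I\subset\{0,\dots,N-1\}$ of visiting times, at least $q$ apart, with $|I|\ge\kappa N$. For $n\in I$ and $m\ge n$ put
\[
x^n_m=f^{m-n}_{\sigma^n\omega}(\zeta(\sigma^n\omega)).
\]
Since distances decrease to their limits,
\begin{equation}\label{e:separated}
d_{\sigma^m\omega}(x^n_m,x^{n'}_m)\ge\varepsilon\quad\text{for distinct }n,n'\in I\text{ and all }m\ge\max(n,n').
\end{equation}
In each case we choose $A_2$, independently of $N$, so as to reach a contradiction.

\medskip

\noindent{\bf Contracting case.} Fix an integer $r>(2D-2)/\kappa$. By Lemma~\ref{l:types}(1) we can choose $k$ and $A_2$ so that for $\omega\in A_2$ at least $r$ of the first $k$ components along the orbit of $\zeta(\omega)$ contain a critical point. Images of contracting components are contracting. So by \eqref{e:separated} two orbits indexed by $I$ never lie in the same component at the same time. Counting critical points up to time $N+k$ gives
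\[
r\kappa N\le(2D-2)(N+k),
\]
which is false for large $N$.

\medskip

\noindent{\bf Neutral case.} Fix $R>\varepsilon$ so large that
\begin{equation}\label{e:R}
\tfrac14\pi\varepsilon^2\kappa\,e^{h(R-\varepsilon/2)}>4\pi(2D+1).
\end{equation}
Hyperbolic balls are relatively compact in the Fatou set. By Lemmas~\ref{l:types}(2) and~\ref{l:area} we can therefore choose $k$, then $M$, and then $A_2$, so that for $\omega\in A_2$ the orbit of $\zeta(\omega)$ satisfies
\[
\prod_{n\ge k}a_n>1-\eta(R),\qquad B_{\sigma^k\omega}\big(f^k_\omega(\zeta(\omega)),R+1\big)\subset E^M_{\sigma^k\omega}.
\]
Take $\omega$ and $I$ as above. Put $m=N+k$ and $X=\{x^n_m:n\in I\}$. Lemma~\ref{l:types}(3) gives
\[
B_{\sigma^m\omega}(X,R)\subset\bigcup_{n\in I}f^{m-n-k}_{\sigma^{n+k}\omega}\big(E^M_{\sigma^{n+k}\omega}\big).
\]
The balls of radius $\varepsilon/2$ around the points of $X$ are disjoint by \eqref{e:separated}. They are embedded discs since $\varepsilon<\ell$, so each has area at least $\pi\varepsilon^2/4$. Lemmas~\ref{l:growth} and~\ref{l:area} now yield
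\[
\tfrac14\pi\varepsilon^2\kappa N\,e^{h(R-\varepsilon/2)}\le C_M+4\pi(2D+1)(N+k).
\]
For large $N$ this contradicts \eqref{e:R}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nowandering}]
Let $\zeta(\omega)$ be the first point of a fixed dense sequence that lies in $V_\omega$. By Proposition~\ref{p:recurrence}, for almost every $\omega\in A$ the components $f^n_\omega(V_\omega)$ and $V_{\sigma^n\omega}$ merge for infinitely many $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:classification}]
Consider the countably many spherical discs $U$ with rational radius and with center $\zeta$ in a fixed countable dense set. Apply Proposition~\ref{p:recurrence} to the constant function $\zeta$ on $A=\{\omega:U\subset\cF_\omega\}$, and discard all resulting null sets.

Given a remaining $\omega$, a point $z\in\cF_\omega$ and $\varepsilon>0$, choose $U\subset\cF_\omega$ so that $z$ is within distance $\varepsilon/3$ of $\zeta$ in the hyperbolic metric of $U$. Then $d_{\omega'}(z,\zeta)\le\varepsilon/3$ for all $\omega'\in A$. The proposition, used with $\varepsilon/3$, gives infinitely many $n$ with $z\in\cF_{\sigma^n\omega}$ and $\delta_{\sigma^n\omega}(f^n_\omega(z),z)<\varepsilon$. If $V$ is contracting, these two points merge into an image of $V$, so the limit distance is zero. The other statements are in Lemma~\ref{l:types}.
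\end{proof}

\begin{remark}
Proposition~\ref{p:recurrence} also extends Fatou's theorem that a parabolic basin contains a critical point. Let $V_\omega$ be simply connected components with $f_\omega(V_\omega)=V_{\sigma\omega}$, and suppose that along all their orbits the spherical distance to the Julia set tends to zero. Then $V_\omega$ contains a critical point of $f_\omega$ with positive probability. Otherwise $\delta_\omega=d_\omega$ on $V_\omega$ almost surely. The proposition, applied on a set where $\zeta(\omega)\in V_\omega$ stays away from $J_\omega$, would then give orbits that return to a definite distance from the Julia set.
\end{remark}

\section{Independent choices of maps}\label{s:iid}

In this section $\Sigma=\cK^{\mathbb N}$ and $f_\omega=\omega_0$, and $\nu=\nu_0^{\mathbb N}$ for a probability measure $\nu_0$ with support $\cK$. This includes finite iterated function systems as in \cite{hpr}. The first part of the next theorem is a global relative of a result of Guerini and Peters \cite{gp20}, who showed that stability at a common neutral fixed point forces simultaneous linearizability.

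\begin{theorem}\label{t:iid}
Suppose that the maps in $\cK$ do not all have the same measure of maximal entropy; for instance, suppose that two of them have different Julia sets. Then for almost every $\omega$,
\begin{enumerate}
\item all limit functions of $(f^n_\omega)$ on components of $\cF_\omega$ are constant;
\item for every $z\in\cF_\omega$ there are infinitely many $n$ such that the spherical distance between $f^{n+m}_\omega(z)$ and $f^m_{\sigma^n\omega}(z)$ tends to $0$ as $m\to\infty$.
\end{enumerate}
\end{theorem}

The proof uses a classical fact on random walks.

\begin{theorem}[see {\cite[Chapter I]{gkr}}]\label{t:gkr}
Consider a random walk with i.i.d.\ steps on a second countable locally compact group $\Gamma$ that is topologically generated by the support of the steps. If with positive probability the walk visits some compact set infinitely often, then $\Gamma$ is amenable and unimodular.
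\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:iid}]
Item (1) implies that almost surely merging orbits approach each other in the spherical metric. So (2) follows from (1) and Theorem~\ref{t:classification}.

Suppose (1) fails. Then there are a disc $U$ and a point $z\in U$ such that, with positive probability, $(f^n_\omega|_U)$ is normal and has a limit function $\varphi$ that is locally injective at $z$. Let $L$ be the set of limit functions on $U$, which is compact on this event. Let $G$ be the semigroup generated by $\cK$.

Almost surely $g\circ L\subset L$ for all $g\in G$. To see this, take $O$ from a countable base of the space of holomorphic maps $U\to\wC$, and a nonempty $O'$ from a countable base of $\cK$. By the conditional Borel--Cantelli lemma, if $f^n_\omega|_U\in O$ for infinitely many $n$, then almost surely $\omega_n\in O'$ for infinitely many of these $n$. This proves the inclusion for $g\in\cK$, and hence for $g\in G$.

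It follows that $G\circ\varphi$ is precompact. So $\varphi(z)$ lies in a component $W$ of the set $\cF(G)$ where $G$ is normal. This set is forward invariant and has countably many components, all hyperbolic. We may thus assume that $W$ is the same on an event of positive probability.

Let $S=\{g\in G:g(W)\subset W\}$. It is nonempty, since the orbit of $z$ visits $W$ infinitely often. Take $g\in S$. Both $g\circ\varphi$ and $\varphi$ are limit functions of one sequence $(f^n_\omega)$. So there are times $n_k$ and maps $u_k\in S$ with $f^{n_k}_\omega\to g\circ\varphi$ and $u_k\circ f^{n_k}_\omega\to\varphi$. A subsequence of $(u_k)$ converges on $W$ to a map $u$ with $u\circ g=\mathrm{id}$. By Hurwitz's theorem $u(W)\subset W$. Then $g\circ u$ is the identity on $g(W)$, and hence on $W$. Thus $S\subset\mathrm{Aut}(W)$. The maps $u_k\circ g$ have degree at least two and accumulate at the identity on $W$. So $\mathrm{Aut}(W)$ is not discrete, and $W$ is conformally a disc, a punctured disc or an annulus.

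The random maps induce a Markov chain on the components of $\cF(G)$, and $W$ is a recurrent state. The compositions between successive returns to $W$ are i.i.d.\ elements of $\mathrm{Aut}(W)$. Let $\Gamma$ be the closed group generated by the support of their law. With positive probability the orbit of $z$ accumulates inside $W$. Since $\mathrm{Aut}(W)$ acts properly, Theorem~\ref{t:gkr} shows that $\Gamma$ is amenable and unimodular.

Therefore $\Gamma$ has an abelian subgroup of index at most two. This is clear for annuli and punctured discs. For the disc, an amenable closed subgroup preserves an interior point, a pair of boundary points, or one boundary point. In the last case it lies in the affine group of the line, whose nonabelian closed orientation preserving subgroups are not unimodular.

So the squares of any two maps in $S\cap\Gamma$ commute on $W$, and hence on $\wC$. Commuting rational maps have the same measure of maximal entropy, so all maps in $S\cap\Gamma$ share one such measure $\mu$. For almost every $\omega$, infinitely many $f^n_\omega$ belong to $S\cap\Gamma$, and for these the normalized pullback of $\mu$ equals $\mu$. As $\mu$ has continuous potentials, its normalized pullbacks converge to $\mu_\omega$. Hence $\mu_\omega=\mu$ almost surely, and by continuity for every $\omega\in\cK^{\mathbb N}$. Taking constant sequences contradicts the hypothesis.
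\end{proof}

\section{Degree $2$ examples}\label{s:examples}

For a single map, each Fatou component merges with one of finitely many components, and its images return to a definite size. We show that neither statement can be added to Theorem~\ref{t:nowandering}. In both examples orbits spend long laminar phases near a common repelling fixed point, to which they are sent from the vicinity of a critical point.

\subsection{Infinitely many components that never merge}

We modify the quadratic example of \cite{hpr}. For $K\ge8$ and $\lambda\in[4,8]$ let
\[
f_0(z)=2z+z^2,\qquad f_\lambda(z)=\lambda\phi(z),\qquad\phi(z)=\frac{z}{(1+z)(1+Kz)}.
\]
The point $0$ is a repelling fixed point of all these maps, and $f_\lambda$ sends the superattracting fixed point $\infty$ of $f_0$ to $0$. At each step, independently, we apply $f_0$ with probability $p=2^{-\gamma}$, where $0<\gamma\le1/2$. Otherwise we apply $f_\lambda$ with $\log\lambda$ uniformly distributed.

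\begin{theorem}\label{t:infinite}
Let $\gamma$ be sufficiently small and then $K$ sufficiently large. Almost surely $\cF_\omega$ has infinitely many components of which no two merge.
\end{theorem}

\begin{proof}
We follow orbits on $(0,\infty)$, where $\phi<1/K$. Cut the sequence of maps into blocks, each consisting of $N\ge0$ copies of $f_0$ followed by one $f_\lambda$. The blocks are independent, $N=n$ has probability $(1-p)p^n$, and $f_0^N(z)=(1+z)^{2^N}-1$. Every block ends in $(0,8/K]$. On $(0,1/K]$ each map multiplies $z$ by a factor between $3/2$ and $8$.

\medskip

\noindent{\bf Step 1.} \emph{Each $z\in(0,8/K]$ lies in $\cF_\omega$ almost surely.}

Attach a weight $b$ to each step, bounding the derivative in the coordinate $\log z$. For $f_0$ take $b=zf_0'(z)/f_0(z)\ge1$. For $f_\lambda$ take
\[
b=\max\Big\{\frac12,\;\Big|\frac1{1+Kz}-\frac z{1+z}\Big|\Big\}\le1,
\]
which equals $1/2$ on $[1/K,1]$. The product of the weights along $f_0^N$ is the derivative of $\log f_0^N$ with respect to $\log z$. By Bernoulli's inequality it is at most $1+2^Nz$.

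Put $s=\gamma/2$, $\theta=(1-2^{-s})8^{-s}$ and $H(z)=2-\theta(Kz)^s$, so that $1\le H\le2$ on $(0,8/K]$. Consider a block that starts at $z$ and ends at $z_+$. Let $w=f_0^N(z)\ge z$, and let $b$ be the weight of the last step. If $2^Nz\le1/2$, then $w<1$. Either $w\le1/K$ and $z_+\ge3z/2$, or else $b=1/2$. In both cases
\[
b^sH(z_+)\le H(z)-c(Kz)^s,\qquad c=\theta\big((3/2)^s-1\big).
\]
The left side is always at most $2$, and the right side is positive. So for every $N$ the total weight $\Pi$ of the block satisfies
\[
\Pi^sH(z_+)\le H(z)-c(Kz)^s+6(2^Nz)^s.
\]
Since $\mathbb E\,2^{sN}<\infty$, for large $K$ we get $\mathbb E\,[\Pi^sH(z_+)]\le H(z)-z^s$.

Let $x_j$ be the point and $\Pi_j$ the product of the weights after $j$ blocks, and let $N_j$ belong to the next block. Then $\Pi_j^sH(x_j)+\sum_{i<j}(\Pi_ix_i)^s$ is a nonnegative supermartingale. Hence $\sup\Pi_j<\infty$ almost surely, and $\sum\mathbb E\,(\Pi_j2^{N_j}x_j)^s<\infty$. In particular $\sum\Pi_j2^{N_j}x_j<\infty$ almost surely.

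Let $z_n$ and $B_n$ be the point and the product of the weights after $n$ single steps. Using $(1+2^ix)\min(1,f_0^i(x))\le3\cdot2^ix$ inside the blocks, we find that almost surely
\[
\sup_nB_n<\infty,\qquad\sum_nB_n\min(1,z_n)<\infty.
\]
In the coordinate $\log z$, on the sector $|\arg z|<1$, the second derivatives of our maps are $O(\min(1,|z|))$. So a complex perturbation $\xi_n$ of $\log z_n$ with $|\xi_n|<1$ satisfies
\[
|\xi_{n+1}|\le\frac{B_{n+1}}{B_n}|\xi_n|\big(1+C\min(1,z_n)|\xi_n|\big).
\]
If $\xi_0$ is small enough, induction gives $|\xi_n|\le2B_n|\xi_0|<1$ for all $n$. All images of a neighborhood of $z$ thus stay in the sector, and Montel's theorem applies.

\medskip

\noindent{\bf Step 2.} \emph{Orbits at very different distances from $0$ tend to stay apart.}

Observe two orbits at the end of a block, just before the multiplication by $\lambda$. Call their values $a\ge a'$ and define the gap $g=\log(a/a')$. The next values are $\phi(e^L-1)$ and $\phi(e^{L'}-1)$, where
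\[
L=2^N\log(1+\lambda a),\qquad L'=2^N\log(1+\lambda a')\le2e^{-g}L,
\]
and $\lambda,N$ are independent of the earlier observations. Put $\chi(L)=L+\log(1+L)$. With error constants that depend only on $K$,
\begin{align*}
-\log\phi(e^L-1)&=\chi(L)-\log L+O(\min(1,L)),\\
\log(L/L')&=g+O(\min(1,L)).
\end{align*}
For large $g$ the next gap $g_+$ therefore satisfies
\begin{equation}\label{e:gap}
g_+=|g-\chi(L)|+O(\min(1,L))\ \text{ if }L\le10g,\qquad g_+\ge4g\ \text{ if }L>10g.
\end{equation}

The variable $\log(1+\lambda a)$ lies in $[2a,8a]$, and its logarithm has density at most $3$. A given value $t$ of $L$ is compatible with at most three values of $N$, each of probability at most $\gamma(8a/t)^\gamma$. So $L$ has density at most $C_0\gamma a^\gamma t^{-1-\gamma}$. Here and below $C_0,C_1,C_2$ are absolute constants. Moreover $L>10g$ whenever $2^N>5g/a$, which has probability at least $\frac14(a/g)^\gamma$.

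Let $\Phi(g)=\min(1,g^{-1/2})$. We split $\mathbb E\,[\Phi(g_+)-\Phi(g)]$ into three parts and use \eqref{e:gap}, assuming that $g\ge g_0$ for a large $g_0=g_0(\gamma,K)$.
\begin{itemize}
\item For $L\le g/4$ we have $\Phi(g_+)-\Phi(g)\le4g^{-3/2}\big(2L+O(\min(1,L))\big)$. This contributes at most $C_1\gamma a^\gamma g^{-1/2-\gamma}$.
\item The Lebesgue integral of $\Phi(g_+)$ over $g/4<L\le10g$ is at most an absolute constant times $\sqrt g$, because $\chi'\ge1$. This range contributes at most $C_2\gamma a^\gamma g^{-1/2-\gamma}$.
\item The range $L>10g$ contributes at most $-\frac18a^\gamma g^{-1/2-\gamma}$.
\end{itemize}
Fix $\gamma$ with $(C_1+C_2)\gamma<1/8$, then $K$ as in Step 1, and then $g_0$. The process $\Phi(g)$, stopped when $g<g_0$, is a supermartingale. If $g_1$ is the gap after the first block, the probability that some gap is less than $g_0$ is thus at most $\mathbb E\,\Phi(g_1)/\Phi(g_0)$.

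\medskip

\noindent{\bf Step 3.} The point $\infty$ lies in the Julia set of $f_\lambda$ but not in that of $f_0$. By Theorem~\ref{t:iid}, if $z,z'\in(0,8/K]$ merge, then almost surely their orbits $z_n,z_n'$ approach each other in the spherical metric. The orbit $z_n$ visits $[1/K,8/K]$ infinitely often, and along these times $|\log(z_n/z_n')|\to0$. Since $f_0$ does not decrease this quantity, the gaps at the ends of the preceding blocks also tend to zero.

For fixed $z$ we have $g_1\to\infty$ almost surely as $z'\to0$. By Step 2 the probability that $z$ and $z'$ merge then tends to zero. Choose points $z^{(j)}$ successively, so that $z^{(j)}$ merges with an earlier one with probability at most $2^{-j}$. Step 1 and the Borel--Cantelli lemma complete the proof.
\end{proof}

\subsection{Shrinking components for logistic maps}

Let $g_a(z)=az(1-z)$.

\begin{theorem}\label{t:shrinking}
There is a stationary sequence $(a_t)$ in $[3.9,4]$, a factor of an i.i.d.\ sequence, such that for the maps $g_{a_t}$ almost surely $1/2$ lies in a Fatou component $V$ with $\mathrm{diam}\,f^n_\omega(V)\to0$.
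\end{theorem}

\begin{proof}
Let $\omega_t$, $t\ge0$, be independent, taking the value $k\ge1$ with probability $1/(k(k+1))$. Let $\tau(t)$ be the first time $t'\ge t+10+\omega_t$ with $\omega_{t'}=\omega_t+1$. Write $L_a$ for the inverse branch of $g_a$ that fixes $0$; near $[0,1/2]$ it has $|L_a'|\le1/2$. The right side of the system
\[
a_t=4-4\,L_{a_{t+1}}\circ\dots\circ L_{a_{\tau(t)-1}}(1/2),\qquad t\ge0,
\]
is a contraction of $[3.9,4]^{\mathbb N}$ in the supremum norm. Indeed, a composition of $n\ge10$ branches sends $1/2$ into $[0,2^{-n-1}]$, with Lipschitz constant at most $n2^{-n}$ in the parameters. The unique solution depends measurably and equivariantly on $\omega$, so it is stationary.

Put $t_k=\tau^k(0)$ and $s_k=t_{k+1}-t_k\ge k$. By construction the orbit of $1/2$ is at $1/2$ at the times $t_k$, in $(0.97,1)$ at the times $t_k+1$, and in $(0,0.16)$ at all other times. Given $\omega_0$, the mean of $s_k$ is $O(k^2)$. So $e_k=\sum_{j\ge0}2^{-j-1}s_{k+j}$ is almost surely finite, and the radii $r_k=12^{-e_k}$ satisfy $r_{k+1}=12^{s_k}r_k^2$. Within distance $1$ of $[0,1]$ we have $|g_a'|\le12$. Hence the disc of radius $r_k$ around $1/2$ at time $t_k$ is mapped, through bounded sets, into the disc of radius $r_{k+1}$ at time $t_{k+1}$. Thus $1/2$ lies in a Fatou component $V$. Its images $V_n$ lie in $\{|z|\le2\}$, are simply connected by the maximum principle, and are symmetric in the real axis.

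The branches $1-L_a$ contract $[0.7,0.8]$ into itself. So each Julia set meets $[0.7,0.8]$, and by symmetry $[0.2,0.3]$. If $n$ is not one of the $t_k$, the interval $V_n\cap\mathbb R$ therefore misses $1/2$, and $g_{a_n}$ is injective on $V_n$. Then $V_n$ misses the line $\mathrm{Re}\,z=1/2$, on which conjugate points have the same image.

To the left of this line $|g_a(z)|\ge1.9|z|$. So $V_{t_k+2}$ lies within distance $2\cdot1.9^{2-s_k}$ of $0$. Pulling back twice, the diameters of $V_{t_k+1}$ and $V_{t_k}$ tend to zero as well. The remaining $V_n$ are images of $V_{t_{k+1}}$ under the contractions $L_a$.
\end{proof}

\begin{remark}
Two questions for independent maps are not answered here. We do not know whether a component can shrink as in Theorem~\ref{t:shrinking}. Nor do we know whether neutral components can occur under the hypothesis of Theorem~\ref{t:iid}; that theorem only shows that their limit functions would be constant.
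\end{remark}

\end{document}
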